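\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\bbS}{\mathbb S}
\newcommand{\D}{\mathbf D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sg}{\mathsf g}
\newcommand{\sG}{\mathsf G}
\newcommand{\sF}{\mathsf F}
\newcommand{\sa}{\mathsf a}
\newcommand{\sA}{\mathsf A}
\newcommand{\sP}{\mathsf P}
\newcommand{\Lb}{\underline L}
\newcommand{\lm}{\lambda}
\newcommand{\kp}{\kappa}
\newcommand{\la}{\lessapprox}
\newcommand{\nrm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\step}[1]{\medskip\noindent{\it #1.}}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{bigTheorem}{Theorem}
\renewcommand{\thebigTheorem}{\Alph{bigTheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
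\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Yang-Mills equations in $H^\sigma$, $\sigma>3/4$]{Global well-posedness of the Yang-Mills equations on $\R^{1+3}$ in $H^\sigma$, $\sigma>3/4$: An approach using the energy flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Yang-Mills equations on $\R^{1+3}$ with a compact structure group are globally well-posed in the temporal gauge for data of any size in $H^\sigma\times H^{\sigma-1}$, for every $\sigma>3/4$. This is the whole range in which local well-posedness is known. It improves on the finite energy theorems of Klainerman-Machedon and Oh, and on the range $\sigma>5/6$ obtained by Gavrus.

The main new ingredient is a gauge-invariant $L^2_tL^\infty_x$ estimate for the curvature smoothed by the Yang-Mills heat flow. It is derived from the energy flux through light cones, and it holds on time intervals much longer than those of the local theory.
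\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Cauchy problem for the \emph{Yang-Mills equations}
\begin{equation}\tag{YM}\D^\mu F_{\nu\mu}=0\end{equation}
on the Minkowski space $\R^{1+3}$, with large data of infinite energy. Global well-posedness at finite energy is due to Klainerman-Machedon \cite{KM}, and Oh \cite{Oh1,Oh2} gave a second proof based on the Yang-Mills heat flow. Gavrus \cite{Ga} used the same flow to reach $H^\sigma$ for $\sigma>5/6$. Local well-posedness is known for $\sigma>3/4$ \cite{Tao,OT}. We close the gap between the local and the global theory.

\subsection{Background: The Yang-Mills equations on $\R^{1+3}$}
Let $G$ be a compact matrix group, and let $\langle\cdot,\cdot\rangle$ be an invariant inner product on its Lie algebra $\mathfrak g$. The metric has signature $(-+++)$. For a $\mathfrak g$-valued 1-form $A$ we write
\[\D_\mu=\partial_\mu+[A_\mu,\cdot],\qquad F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu],\qquad E_k=F_{0k}.\]
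The equations are invariant under gauge transforms $A\mapsto UAU^{-1}-\partial U\,U^{-1}$ and under the scaling $A\mapsto cA(ct,cx)$. The latter multiplies the energy by $c$, and the critical Sobolev exponent is $1/2$. The \emph{temporal gauge} is $A_0=0$.

An \emph{initial data set} is a pair $(\bar A,\bar E)=(A_k,E_k)|_{t=0}$ satisfying the constraint $\partial_k\bar E_k+[\bar A_k,\bar E_k]=0$. We put $\cH^\sigma=H^\sigma(\R^3)\times H^{\sigma-1}(\R^3)$. A function is \emph{regular} if it is smooth in all other variables with values in $H^\infty_x$. A gauge transform $U$ is regular if $U-\mathrm{Id}$ is. Regular data sets have global regular solutions in the temporal gauge \cite{EM,KM,Oh2}.

\subsection{Previous approaches}
Eardley-Moncrief \cite{EM} bounded the curvature of a smooth solution pointwise, using the Kirchhoff formula and the energy flux through a backward light cone. Klainerman-Rodnianski \cite{KR1} gave a gauge-covariant form of that argument. The finite energy theory \cite{KM,Oh1,Oh2} rests on null form estimates in a well-chosen gauge.

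Below the energy class, the usual tool is an almost conserved energy \cite{CKSTT}. Keel-Roy-Tao \cite{KRT} applied it to the Maxwell-Klein-Gordon system. Gavrus \cite{Ga} made it gauge-invariant by using the energy $\cE(t,\lm)$ that remains after running the Yang-Mills heat flow for time $\lm^{-2}$. For $\cH^\sigma$ data this is at most $M\approx\lm^{2-2\sigma}$. The local theory applies on time intervals of length $1/M$, and on each of them $\cE$ changes by a fraction of about $(M/\lm)^{1/2}$. Adding these errors controls the solution up to time $\lm^{1/2}M^{-3/2}$, which tends to infinity with $\lm$ when $\sigma>5/6$.

\subsection{Main idea of our approach}
We use the energies of \cite{Ga}, but show that $n$ intervals cost only $\sqrt n$ times as much as one. This gives control almost up to time $\lm M^{-2}$, which tends to infinity when $\sigma>3/4$. The energy and the flux through all backward cones are propagated together, in three steps.

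\step{Step 1} On a light cone, (YM) contains a Hodge system for the derivative of the connection along the generators. Inverting it covariantly shows that, in the gauge that is parallel along the generators, the connection is controlled by the flux, with almost no growth in the length of the cone. The use of null Hodge systems to control integrals along generators is familiar from the Einstein equations \cite{KR2}.

\step{Step 2} We insert this bound into the Kirchhoff formula of \cite{EM,KR1}. Since the fundamental solution in three dimensions is positive, we obtain an $L^2_tL^\infty_x$ estimate for the smoothed curvature on the whole long interval. (Long-time Strichartz estimates were combined with almost conservation laws for the radial cubic wave equation by Dodson \cite{Do}.)

\step{Step 3} The change in energy or flux is a cubic integral with the null structure of \cite{KM}. Nearly collinear interactions are small by Step 2. The others are removed by a normal form \cite{Sh} in local gauges.

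\subsection{Statement of the Main Theorem}
We use the local theory in the following form. It is due to Tao \cite{Tao} for small data and to Oh-Tataru \cite{OT} in general. For the version in global Sobolev spaces and the density statement, see \cite[Corollary 1.4 and Section 3]{Ga}.

\begin{theorem}[Local well-posedness]\label{thm:lwp}
Let $3/4<\sigma<1$. For every $R$ there is $T_R>0$ such that each data set of $\cH^\sigma$ norm at most $R$ has a temporal gauge solution with $(A,\partial_tA)\in C([-T_R,T_R],\cH^\sigma)$, of norm at most $C_R$. The solution depends locally Lipschitz continuously on the data, keeps any higher Sobolev regularity, and obeys finite speed of propagation. Regular data sets are dense among $\cH^\sigma$ data sets.
\end{theorem}

Solutions are always understood as limits of regular solutions. They are unique in this class.

\begin{MainTheorem}
Let $3/4<\sigma<1$.
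\begin{enumerate}
\item For every data set in $\cH^\sigma$, the solution of Theorem \ref{thm:lwp} extends to all $t\in\R$. If the data have norm at most $R$, then
\begin{equation}\label{eq:main}\sup_{|t|\le T}\nrm{(A,\partial_tA)(t)}_{\cH^\sigma}\le C_{\sigma,R,T}\qquad\text{for every }T.\end{equation}
The solution depends locally Lipschitz continuously on the data on bounded time intervals.
\item Every data set in $H^\sigma_{loc}\times H^{\sigma-1}_{loc}$ has a global temporal gauge solution that is continuous in time with values in this space.
\end{enumerate}
\end{MainTheorem}

Part (2) includes the data in $(\dot H^1\cap L^3)\times L^2$ treated in \cite{Oh2}.

\begin{remark}
We do not reach the scaling exponent. For $1/2<\sigma\le3/4$ even local well-posedness is open, although it is known for the Maxwell-Klein-Gordon system \cite{MS}. Our a priori estimates do not use the local theory, but they too stop at $3/4$.
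\end{remark}

\subsection{Outline of the paper}
Section \ref{sec:red} reduces the Main Theorem to Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}. Section \ref{sec:par} contains the parabolic estimates. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:AB}. Theorem \ref{thm:C}, the core of the paper, is reduced in Section \ref{sec:C} to two propositions. These are proved in Section \ref{sec:str} (Steps 1 and 2) and Section \ref{sec:inc} (Step 3).

\section{Notations and Conventions}
The letter $F$ stands for all components of the curvature. We identify it with $(E,B)$, where $F_{jk}=\epsilon_{jkl}B_l$, so $|F|^2=|E|^2+|B|^2$. Repeated spatial indices are summed. The symbol $\D$ without an index is the spatial covariant gradient. We write $L^pL^q$ for $L^p_tL^q_x$.

We put $K_s(x)=s^{-3/2}e^{-c|x|^2/s}$. Like an implicit constant, $c>0$ may change finitely many times from line to line. Thus $K_s*K_{s'}\lesssim K_{s+s'}$, and $K_s\lesssim K_s*K_s$. Convolutions are in $x$.

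We use freely Kato's inequality, the covariant Sobolev inequalities, and the domination of covariant heat flows by the scalar one; see \cite[\S4.2]{Oh2}.

\section{Reduction of the Main Theorem}\label{sec:red}
\subsection{Preliminaries}
A regular solution of (YM) extends to a regular solution of the \emph{dynamic Yang-Mills heat flow}
\[F_{s\mu}=\D_kF_{k\mu},\qquad s\ge0,\]
which is unique in the \emph{caloric gauge} $A_s=0$. This follows from the global theory of the spatial flow \cite{Ra} and the linear equation for $E$; see \cite[Section 6]{Oh2}. We write $X_{(\lm)}$ for the restriction of $X$ to $s=\lm^{-2}$, and call $\lm$ the \emph{level}. Set
\[\cE(t,\lm)=\tfrac12\nrm{F_{(\lm)}(t)}_{L^2}^2,\qquad \cL=\D_s-\D_k\D_k,\qquad w_\nu=\D^\mu F_{\nu\mu}.\]
The \emph{tension field} $w$ vanishes at $s=0$. By \cite[\S1.5 and \S5.1]{Oh2},
\begin{equation}\label{eq:heat}
\begin{gathered}
\cL F_{\mu\nu}=-2[F_{\mu k},F_{\nu k}],\qquad \cL w_\nu=2[F_{\nu k},w_k]+Q_\nu,\\
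Q_\nu=2[F^{\mu k},\D_\mu F_{\nu k}+\D_kF_{\nu\mu}]=-2[E_k,\D_0F_{\nu k}+\D_kF_{\nu0}].
\end{gathered}
\end{equation}
In the last step, the terms with spatial $\mu$ cancel by antisymmetry. The Bianchi identity and the definition of $w$ give
\begin{gather}
\D_0E_l=\D_kF_{kl}+w_l,\qquad \D_0F_{kl}=\D_kE_l-\D_lE_k,\qquad \D_kE_k=w_0,\label{eq:max}\\
Q_i=-2[E_k,\D_iE_k-2\D_kE_i],\label{eq:Qi}\\
\tfrac12\partial_t|F|^2=\partial_k\langle E_l,F_{kl}\rangle+\langle w_k,E_k\rangle.\label{eq:en}
\end{gather}

Fix $0<\theta<1/2$. An \emph{envelope} is a positive non-decreasing function $M$ with $M(m\lm)\le m^\theta M(\lm)$ for $m\ge1$.

\subsection{Reduction of the Main Theorem to Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}
In all three theorems, $A$ is a regular solution of (YM), extended by the heat flow.

\begin{bigTheorem}[Estimates at $t=0$]\label{thm:A}
Let $3/4<\sigma<1$ and $2-2\sigma<\theta<1/2$, and suppose that the data have $\cH^\sigma$ norm at most $R$. There are $N_R\ge1$ and an envelope $M$ on $[1,\infty)$ with
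\begin{equation}\label{eq:env}M(\lm)\le C_R\lm^{2-2\sigma},\qquad\int_1^\infty\lm^{2\sigma-2}M(\lm)\frac{d\lm}\lm\le C_R,\end{equation}
such that the following holds for $\lm\ge N_R$. We have $\cE(0,\lm)\le M(\lm)$, and a regular gauge transform takes the spatial connection $A_{(\lm)}(0)$ to one of $H^\sigma$ norm at most $C_R$.
\end{bigTheorem}

\begin{bigTheorem}[Fixed-time estimates]\label{thm:B}
In the setting of Theorem \ref{thm:A}, let $N\ge N_R$, with $N/M(N)$ larger than a suitable constant. Suppose that $\cE(t,\lm)\le2M(\lm)$ for $|t|\le T$ and $\lm\ge N$. Then for each $|t|\le T$, a regular gauge transform on $\R^3$ takes $(A,E)(t,s=0)$ to a data set of $\cH^\sigma$ norm at most $C_{R,T,N}$.
\end{bigTheorem}

\begin{bigTheorem}[Long time estimates]\label{thm:C}
Let $0<\delta<1-2\theta$. There is $\Lambda_0=\Lambda_0(\theta,\delta,G)$ with the following property. Let $M$ be an envelope on $[N,\infty)$ with $N\ge\Lambda_0M(N)$, and suppose that $\cE(0,\lm)\le M(\lm)$ for $\lm\ge N$. Then
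\[\cE(t,\lm)\le2M(\lm)\qquad\text{for }\lm\ge N\text{ and }|t|\le N^{1-\delta}M(N)^{\delta-2}.\]
\end{bigTheorem}

\begin{proof}[Proof of the Main Theorem, assuming Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}]
We first prove \eqref{eq:main} for a regular solution. Fix $\theta$ and $\delta$ as above. By \eqref{eq:env}, both $N/M(N)$ and $N^{1-\delta}M(N)^{\delta-2}$ tend to infinity with $N$, at a rate depending only on $R$. So for a suitable $N=N(R,T)$, Theorems \ref{thm:C} and \ref{thm:B} apply on $[-T,T]$. For each $t_0$ in this interval we obtain $U=U(x)$ such that the transformed solution $\tilde A$ has data of norm at most $R_1=C_{R,T}$ at time $t_0$. It is still in the temporal gauge, so its norm is at most $C_{R_1}$ for $|t-t_0|\le T_{R_1}$.

We have $\partial_xU=UA(t_0)-\tilde A(t_0)U$, and $U$ is bounded. This bounds $\partial_xU$ in $L^3$. Hence multiplication by $U^{\pm1}$ is bounded on $L^2$ and $H^1$, and so on $H^\gamma$ for $|\gamma|\le1$. The same identity now bounds $\partial_xU$ in $H^\sigma$. Undoing the gauge transform, we bound the norm of $A$ on $|t-t_0|\le T_{R_1}$ in terms of $R_1$ and its norm at $t_0$. Since $T_{R_1}$ does not depend on $t_0$, finitely many steps give \eqref{eq:main}. Part (1) follows by density and repeated use of Theorem \ref{thm:lwp}.

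For Part (2), by finite speed of propagation it suffices to find a data set in $\cH^\sigma$ that agrees with $(\bar A,\bar E)$ on a given ball $\{|x|<r\}$. Take $\chi_1,\chi_2\in C_c^\infty$ with $\chi_1=1$ on $\{|x|<2r\}$ and $\chi_2=1$ near $\operatorname{supp}\chi_1$. Use the connection $\chi_2\bar A$. Then $\psi=\D_k(\chi_1\bar E_k)=\nabla\chi_1\cdot\bar E$ lies in $H^{\sigma-1}$ and has compact support in $\{|x|\ge2r\}$. By the Kato and Sobolev inequalities on the exterior of the ball,
\[|(\psi,\phi)|\le C\nrm{\D\phi}_{L^2(|x|>r)}\qquad\text{for }\phi\in C_c^\infty(\R^3).\]
The Riesz representation theorem gives $e\in L^2$, vanishing on the ball, with $\D_ke_k=-\psi$. The pair $(\chi_2\bar A,\chi_1\bar E+e)$ is the required data set.
\end{proof}

\section{Analysis of covariant parabolic equations}\label{sec:par}
In this section we assume that, on a time interval $I$,
\begin{equation}\label{eq:B1}\cE(t,\lm)\le4M(\lm)\qquad\text{for }\lm\ge N.\end{equation}
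Extend $M$ by $M(\lm)=M(N)$ for $\lm<N$, and put $\Lambda(\lm)=\lm/M(\lm)$. This function is increasing. We consider only levels with $\Lambda(\lm)\ge\Lambda_1$, where $\Lambda_1$ is a large constant, and we assume that $N$ is such a level. Implicit constants do not depend on $\Lambda_1$.

\subsection{Pointwise estimates}
Let $\cP(s,s')$ be the propagator of $\cL$ at a fixed time $t$, and define
\[W_\lm=\int_\lm^\infty\kp^{-1}K_{\lm^{-2}}*|F_{(2\kp)}|^2\,\frac{d\kp}\kp.\]

\begin{lemma}\label{lem:par}
Let $s=\lm^{-2}$ and $0\le s'<s$. Then
\begin{align}
\nrm{\D^kF_{(\lm)}}_{L^2}+\lm^{-3/2}\nrm{\D^kF_{(\lm)}}_{L^\infty}&\lesssim_k\lm^kM(\lm)^{1/2},\label{eq:p1}\\
|\D^k\cP(s,s')\psi|&\lesssim(s-s')^{-k/2}K_{s-s'}*|\psi|\qquad(k=0,1),\label{eq:p2}\\
|\D^kF_{(\lm)}|&\lesssim_k\lm^kK_s*|F_{(2\lm)}|,\label{eq:p3}\\
|w_{(\lm)}|+\lm^{-1}|\D w_{(\lm)}|&\lesssim W_\lm,\qquad\nrm{W_\lm}_{L^p}\lesssim\lm^{2-3/p}M(\lm).\label{eq:p4}
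\end{align}
\end{lemma}

\begin{proof}
After scaling, \cite[Proposition 5.2]{Oh2} states that $\nrm{\D^kF_{(\lm)}}_{L^2}\lesssim_k\lm^k\cE(t,\lm^*)^{1/2}$ whenever $\lm^*\ge2\lm$ and $\cE(t,\lm^*)/\lm$ is small. Taking $\lm^*=\max(2\lm,N)$ and using the Sobolev inequalities gives \eqref{eq:p1}. In particular $|\D^kF|\lesssim s^{-1-k/2}$ and $\int_0^s\nrm{F}_{L^\infty}ds'\lesssim1$.

The case $k=0$ of \eqref{eq:p2} is the domination by the scalar heat flow. With Gronwall's inequality it also gives
\begin{equation}\label{eq:mp}|F(s)|\lesssim e^{(s-s')\Delta}|F(s')|.\end{equation}
For derivatives at $(x,s)$, let $\varrho^2=(s-s')/2$. Choose the caloric gauge in which $A(s)$ is radial about $x$. On $B(x,\varrho)\times[s-\varrho^2,s]$ the curvature bounds and $\partial_sA=O(|\D F|)$ give $|\partial_x^kA|\lesssim\varrho^{-1-k}$. Interior parabolic estimates then bound $\varrho^k$ times the $k$-th derivatives of a solution by its supremum on this cylinder. This proves \eqref{eq:p2} and, with $s'=s/4$, \eqref{eq:p3}.

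We record the resulting form of Duhamel's formula. For $m\ge1$ put
\[K^m=K_{\lm^{-2}-(m\lm)^{-2}},\qquad d\varpi(m)=(1-m^{-2})^{-1/2}\,\frac{dm}m,\]
where $K^1*$ is the identity. If $X$ vanishes at $s=0$, then
\begin{equation}\label{eq:duh}|X_{(\lm)}|+\lm^{-1}|\D X_{(\lm)}|\lesssim\int_1^\infty(m\lm)^{-2}K^m*|(\cL X)_{(m\lm)}|\,d\varpi(m).\end{equation}
We have $K^m*W_{m\lm}\lesssim W_\lm$. By \eqref{eq:mp}, the integrand in the definition of $W_\lm$ is itself $O(W_\lm)$ for each $\kp$, so the integrable singularity of $\varpi$ is harmless. Now $|\cL w|\lesssim|F||\D F|+|F||w|$. Using \eqref{eq:p3} on the first term and Gronwall's inequality on the second gives $|w_{(\lm)}|\lesssim W_\lm$. Then \eqref{eq:duh} bounds $\D w$. The bound for $W_\lm$ follows from \eqref{eq:p1} and $\theta<1$.
\end{proof}

\subsection{Null structure of the tension field}
Fix a constant unit vector $\omega$ and an oriented orthonormal basis $e_c$ of $\omega^\perp$. The indices $c,d$ take the values $1,2$ and refer to this basis. Put $L=\partial_\omega-\partial_t$ and $\Lb=\partial_\omega+\partial_t$. The \emph{good components} of $F$ are
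\[\sg=(\alpha,\rho,\varsigma),\qquad\alpha_c=F_{Lc}=F_{\omega c}-E_c,\quad\rho=E_\omega,\quad\varsigma=F(e_1,e_2).\]
From \eqref{eq:max} and the Bianchi identity,
\begin{equation}\label{eq:null}
\begin{aligned}
\D_L\rho&=\D_c\alpha_c-w_L,&\D_{\Lb}\alpha_c&=-\D_c\rho-\D_dF_{dc}-w_c,\\
\D_L\varsigma&=\D_1\alpha_2-\D_2\alpha_1,\qquad&\D_LE_c&=-\D_\omega\alpha_c-\D_dF_{dc}-w_c.
\end{aligned}
\end{equation}
In particular $|\D_0\sg|+|\D_LE_c|\lesssim|\D\sg|+|w|$. At level $\kp$ we define
\[\sF=|F|+\kp^{-1}|\D F|,\qquad\sG=|\sg|+\kp^{-1}\big(|\D\sg|+|\D_\perp E|+|w|\big),\]
where $\D_\perp=(\D_c)_{c=1,2}$. Note that $\sg$ and $\sG$ are functions of $(t,x,\omega)$.

\begin{lemma}\label{lem:nullw}
At level $\kp$ we have
\begin{equation}\label{eq:onegood}|Q_c|+|Q_L|+|F||w|\lesssim\kp\,\sG\sF.\end{equation}
Moreover $w_L=\D_Lg+\D_cg^c+w^\sharp$, where $g,g^c,w^\sharp$ vanish at $s=0$ and satisfy
\begin{gather*}
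|\cL g|+|\cL g^c|\lesssim|\sg||F|,\qquad|\cL w^\sharp|\lesssim\kp|\sg|\sG+|F|W_\kp,\\
\kp|g|+|\D g|+|\D g^c|+|w^\sharp|\lesssim W_\kp.
\end{gather*}
The functions $g$, $\D_cg^c$ and $w^\sharp$ are smooth in $(t,x,\omega)$.
\end{lemma}

\begin{proof}
Each term of $Q_c$ in \eqref{eq:Qi} contains $\D_\perp E$ or $\rho$. Since $F_{L\omega}=F_{L0}=-\rho$, \eqref{eq:heat} gives
\[Q_L=-2[E_c,\D_0\alpha_c]+2[E_c,\D_c\rho]+2[\rho,\D_{\Lb}\rho].\]
This proves \eqref{eq:onegood}. Writing $2\D_0=\D_{\Lb}-\D_L$ and using \eqref{eq:null}, we find
\begin{align*}
Q_L&=[E_c,\D_L\alpha_c]+[E_c,3\D_c\rho+\D_dF_{dc}+w_c]+2[\rho,\D_{\Lb}\rho]\\
&=\D_L[E_c,\alpha_c]+\D_c\big(3[E_c,\rho]+[E_d,F_{cd}]\big)+O(\kp|\sg|\sG+|F||w|).
\end{align*}
Define $g$ and $g^c$ by $\cL g=[E_c,\alpha_c]$ and $\cL g^c=3[E_c,\rho]+[E_d,F_{cd}]$, with zero data. The heat flow equation gives $\cL\D_\mu X=\D_\mu\cL X-2[F_{k\mu},\D_kX]$ for every $\mu$. The claims now follow from \eqref{eq:duh}, as in the proof of \eqref{eq:p4}.
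\end{proof}

\section{Estimates at fixed times: Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:AB}
\begin{proof}[Proof of Theorem \ref{thm:A}]
We may assume $R\ge1$. At $t=0$ we use the DeTurck gauge $A_s=\partial_kA_k$. There the flow is a semilinear heat system, locally well-posed in $H^1\times L^2$, and regular solutions are equivalent to the caloric one by a regular gauge transform \cite{Oh1}. The nonlinear terms have the form $A\partial A$ and $A^3$ in the equation for $A$, and $\partial(AE)$, $\partial A\,E$ and $A^2E$ in the equation for $E$. Let $y(s)=\nrm{(A,E)(s)}_{\cH^1}$. For $s\le1$, the Sobolev inequality and the $L^p$-$L^2$ heat estimates give
\[\nrm{(A,E)(s)-e^{s\Delta}(\bar A,\bar E)}_{\cH^1}\lesssim\int_0^s\big((s-s')^{-3/4}y^2+(s-s')^{-1/2}y^3\big)\,ds'.\]
If $y(s)\lesssim Rs^{(\sigma-1)/2}$, the right side is $O(R^2s^{\sigma-3/4}+R^3s^{(3\sigma-2)/2})$. By continuity, the solution exists and the left side is at most $1$ for $s\le N_R^{-2}$, if $N_R$ is large. Hence $\nrm{A(s)}_{L^4}\lesssim\nrm{A(s)}_{H^\sigma}\lesssim R$. It follows that $\cE(0,\lm)\le M(\lm)$ for $\lm\ge N_R$, where
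\[M(\lm)=C_R\Big(1+\int\min(1,\lm/\langle\xi\rangle)^\theta\big(\langle\xi\rangle^2|\widehat{\bar A}|^2+|\widehat{\bar E}|^2\big)\,d\xi\Big).\]
This is an envelope, and it satisfies \eqref{eq:env} because $0<2-2\sigma<\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Constants here may depend on $R,T,N$. We use the caloric-temporal gauge of \cite{Oh2}: $A_s=0$, and $A_0=0$ at level $N$. It is reached by solving an ODE in $t$. By Theorem \ref{thm:A} we may arrange that $\nrm{A_{(N)}(0)}_{H^\sigma}\lesssim1$. We will use
\[\nrm{\partial_x\psi}_{L^2}\lesssim(1+\nrm A_{L^3})\nrm{\D\psi}_{L^2}.\]

Since $\partial_tA_{(N)}=E_{(N)}$, the bound \eqref{eq:p1} controls $A_{(N)}(t)$ in $L^2\cap L^3$. It then controls $E_{(N)}(t)$ in $H^1$, and so $A_{(N)}(t)$ in $H^\sigma$. Next, $\nrm{\partial_sA}_{L^3}\lesssim\lm^{3/2}M(\lm)^{1/2}$ at level $\lm$. This is integrable in $s$, so $A$ is bounded in $L^3$ at all levels $\lm\ge N$. Therefore \eqref{eq:p1} and \eqref{eq:heat} show that $u_\lm=\lm^{-2}(\partial_sA,\partial_sE)_{(\lm)}$ satisfies
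\[\lm\nrm{u_\lm}_{\cH^0}+\nrm{u_\lm}_{\cH^1}\lesssim M(\lm)^{1/2}.\]
The part of $u_\lm$ at dyadic frequency $\kp$ thus has $\cH^\sigma$ norm at most a constant times $\lm^{\sigma-1}M(\lm)^{1/2}\min((\kp/\lm)^\sigma,(\lm/\kp)^{1-\sigma})$. By Schur's test and \eqref{eq:env},
\[(A,E)|_{s=0}=(A,E)_{(N)}-2\int_N^\infty u_\lm\frac{d\lm}\lm\]
is bounded in $\cH^\sigma$.
\end{proof}

\section{Long time estimates: Proof of Theorem \ref{thm:C}}\label{sec:C}
Put $b=(1-\delta)/2$, so that $\theta<b<1/2$. We choose $\epsilon>0$ small in terms of $\delta$ and $b-\theta$, then $\Lambda_1$ large, then $\Lambda_0\ge\Lambda_1^{4/\delta}$ large. The function
\[\tau(\lm)=\Lambda(\lm)^{1-\delta}/M(\lm)\]
is non-decreasing, since $\delta<1-2\theta$. By time reversal it suffices to work on $I=[0,T]$ with $T\le\tau(N)$.

Let $I'=[t_0,t_1]\subset I$ and $z=(t_z,x_z)\in I'\times\R^3$. The backward cone $C_z$ consists of the points $(t_z-r,x_z+r\omega)$ with $\omega\in\bbS^2$ and $0\le r\le r_z:=t_z-t_0$. Its section at a given $r$ is a sphere $S_r$. A function of $(t,x,\omega)$ is restricted to $C_z$ by taking $\omega$ to be the direction of the generator. Define
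\[\nrm\psi_{\cC(I')}^2=\sup_z\int_0^{r_z}\nrm\psi_{L^2(S_r)}^2\,dr.\]
Our bootstrap assumptions are \eqref{eq:B1} and
\begin{equation}\label{eq:B2}\nrm{\sg_{(\lm)}}_{\cC(I)}^2\le8M(\lm)\qquad\text{for }\lm\ge N.\end{equation}

\begin{proposition}[Long time Strichartz estimate]\label{prop:str}
Assume \eqref{eq:B1} and \eqref{eq:B2}. If $\Lambda(\lm)\ge\Lambda_1$ and $|I'|\le\tau(\lm)$, then
\[\nrm{F_{(\lm)}}_{L^2L^\infty(I')}\le\Lambda(\lm)^\epsilon\lm M(\lm)^{1/2},\qquad\nrm{\sG_{(\lm)}}_{\cC(I')}\lesssim M(\lm)^{1/2}.\]
\end{proposition}

\begin{proposition}[Increments of energy and flux]\label{prop:inc}
Assume \eqref{eq:B1} and \eqref{eq:B2}, and let $\lm\ge N$. Let $\Omega\subset I\times\R^3$ be a slab $[0,t]\times\R^3$ or a solid backward cone with base in $\{t=0\}$. Then
\[\Big|\iint_\Omega\langle w_k,E_k\rangle_{(\lm)}\,dx\,dt\Big|\lesssim\Lambda(\lm)^{-\delta/10}M(\lm).\]
\end{proposition}

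\begin{proof}[Proof of Theorem \ref{thm:C}, assuming the propositions]
The solution is regular and $M\ge M(N)>0$. So the left sides of \eqref{eq:B1} and \eqref{eq:B2}, divided by $M(\lm)$, are continuous in time uniformly in $\lm\ge N$, and both bounds hold for small $T$. Integrate \eqref{eq:en} over $\Omega$. The flux density on a backward cone is
\[\tfrac12|F|^2-\langle E_l,F_{\omega l}\rangle=\tfrac12|\sg|^2.\]
If $\Lambda_0$ is large, Proposition \ref{prop:inc} gives $\cE(t,\lm)\le2M(\lm)$ and $\nrm{\sg_{(\lm)}}_{\cC(I)}^2\le4M(\lm)$. This closes the bootstrap.
\end{proof}

Both propositions are scale invariant. \emph{In their proofs we rescale so that $M(\lm)=1$ at the level $\lm$ under study.} Then $\Lambda(\lm)=\lm$ is large and $\tau(\lm)=\lm^{1-\delta}=\lm^{2b}$. We write $X\la Y$ for $X\lesssim\lm^{C\epsilon}Y$ with an absolute constant $C$. This absorbs powers of $\log\lm$. Higher levels are written $\lm'=m\lm$, and fields without a subscript are at level $\lm$.

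\section{Estimates on light cones: Proof of Proposition \ref{prop:str}}\label{sec:str}
All norms in this section are over $I'$. By continuity in $|I'|$, we may assume that the first estimate of the proposition holds with an extra factor $2$ at every level $\ge\lm$. Since $\tau$ and $\Lambda$ are monotone, each of these levels satisfies the same hypotheses as $\lm$. So it suffices to remove the factor $2$ at level $\lm$, and to bound $\sG$ there. By \eqref{eq:p1}, \eqref{eq:p3} and $\theta+2\epsilon\le b$,
\begin{equation}\label{eq:S}\nrm{\sF_{(m\lm)}}_{L^\infty L^2}\lesssim m^{b/2},\qquad\nrm{\sF_{(m\lm)}}_{L^2L^\infty}\la m^{1+b/2}\lm\qquad(m\ge1).\end{equation}

\subsection{Flux estimates}
The family of cones is invariant under spatial translations. Hence, for convolution at fixed $\omega$,
\begin{equation}\label{eq:transl}\nrm{K_s*|\psi|}_\cC+\nrm{(K_s*|\psi|^2)^{1/2}}_\cC\lesssim\nrm\psi_\cC.\end{equation}
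Every translate of $K_{\lm^{-2}}$ has integral $O(\lm)$ over $S_r$. Therefore
\begin{equation}\label{eq:trace}
\begin{gathered}
\nrm{K_{\lm^{-2}}*\psi}_{L^1(S_r)}\lesssim\lm\nrm\psi_{L^1},\\
\nrm{K_{\lm^{-2}}*\psi}_{L^2(S_r)}\lesssim\min(r\lm^{3/2},\lm^{1/2})\nrm\psi_{L^2}.
\end{gathered}
\end{equation}
This applies to $F$ and $W_\lm$, which are dominated by such convolutions.

\begin{lemma}\label{lem:flux}
For every $\kp>0$,
\begin{equation}\label{eq:W}\Big\Vert\int_\lm^\infty\lm'^{-1}K_{\kp^{-2}}*|F_{(2\lm')}|^2\frac{d\lm'}{\lm'}\Big\Vert_{L^2L^2}\la(\kp^3/\lm)^{b/2}.\end{equation}
Moreover $\nrm{W_\lm}_{L^2L^2}\la\lm^b$, $\nrm{W_\lm}_\cC\lesssim\lm$, and $\nrm{\sG_{(m\lm)}}_\cC\lesssim m^{b/2}$ for $m\ge1$.
\end{lemma}

\begin{proof}
By \eqref{eq:S}, the integrand in \eqref{eq:W} has norm $\la m^b$. By Young's inequality from $L^1$ to $L^2$ and $|I'|\le\lm$, it also has norm $\lesssim\kp^{3/2}\lm^{-1/2}m^{b-1}$. Integrating the smaller bound gives \eqref{eq:W}. Taking $\kp=\lm$ and using \eqref{eq:trace}, we get $\nrm{W_\lm}_\cC\la\lm^{1/2+b}=\lm^{1-\delta/2}$.

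We now show that $\nrm\sG_\cC\lesssim1$. The same argument at level $m\lm$ gives the bound $M(m\lm)^{1/2}\le m^{b/2}$ there. For constant $\omega$ we have $|\cL\sg|\lesssim|F|^2$. Duhamel's formula from the level $\lm^*=\max(2\lm,N)$ gives
\[|\sg|+\lm^{-1}|\D\sg|\lesssim K_{\lm^{-2}}*|\sg_{(\lm^*)}|+\lm^{-1}W_\lm.\]
By \eqref{eq:B2} and \eqref{eq:transl}, this has $\cC$ norm $O(1)$.

It remains to bound $\D_cE_d$. By \eqref{eq:max} and \eqref{eq:null}, its trace $w_0-\D_\omega\rho$ and its antisymmetric part $\D_0\varsigma$ are $O(|\D\sg|+|w|)$. Bochner's formula for the tangential part of $E$ on $S_r$ therefore gives
\[\int_{S_r}|\D_\perp E|^2\lesssim\int_{S_r}\big(|\D\sg|^2+|w|^2+r^{-2}|F|^2+|\varsigma||F|^2\big).\]
By \eqref{eq:trace}, $\nrm{r^{-1}F}_\cC\lesssim\lm$. The last term has integral in $r$ at most $\nrm\sg_\cC\nrm F_{L^2L^\infty}\sup_r\nrm F_{L^2(S_r)}\la\lm^{3/2}$. So $\nrm{\D_\perp E}_\cC\lesssim\lm$.
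\end{proof}

\subsection{The connection on a cone}
Fix $C_z$ and use the gauge given by parallel transport from the vertex along the generators. The connection on the cone is then a path $a(r)$ of connections on the unit sphere $\bbS^2$, with $a(0)=0$. A dot denotes $\partial_r$ along the cone, and $\nrm\cdot_p$ is the norm of $L^p(\bbS^2)$. We have $|\dot a|=r|\alpha|$, and the curvature of $a$ is $r^2\varsigma$.

\begin{lemma}\label{lem:ell}
Let $D$ be the covariant derivative on $\mathfrak g$-valued tensors on $\bbS^2$ given by any smooth connection, and let $H=1+D^*D$. Let $p>2$ and $p_0>1$. If $H\beta=u_0+D^*u_1$, then $\nrm\beta_\infty\le C_{p,p_0}(\nrm{u_0}_{p_0}+\nrm{u_1}_p)$, uniformly in the connection.
\end{lemma}

\begin{proof}
By Kato's inequality $|H^{-1}u_0|\le(1-\Delta)^{-1}|u_0|$, which handles $u_0$. Suppose that $u_0=0$. For $y>0$, test the equation with $\phi=\vartheta\beta$, where $\vartheta=(1-y/|\beta|)_+$. On $\{|\beta|>y\}$,
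\[\langle D\beta,D\phi\rangle=\vartheta|D\beta|^2+(1-\vartheta)\big|\nabla|\beta|\big|^2\ge\max\big(|D\phi|^2,\big|\nabla|\beta|\big|^2\big).\]
Hence $\nrm{(|\beta|-y)_+}_{H^1}^2\le\nrm{u_1}_p^2\,|\{|\beta|>y\}|^{1-2/p}$. Since $H^1(\bbS^2)$ embeds in every $L^q$ with $q<\infty$, Stampacchia's iteration \cite{St} gives the claim.
\end{proof}

\begin{lemma}\label{lem:cone}
There are a constant $\sP\la1$ and a function $f\ge0$ with $\nrm f_{L^2(0,r_z)}\lesssim1$ such that, for $0<r\le r_z$,
\[\nrm{(|a|-\sP r)_+}_2\lesssim1,\qquad\nrm{(|\dv a|+|a|^2-\sP r^2)_+}_2\la r(1+f(r)).\]
Here $\dv$ is the ordinary divergence on $\bbS^2$.
\end{lemma}

\begin{proof}
\step{Step 1. The Hodge system}
Let $\mathcal D=(\dv_a,\curl_a)$, acting on 1-forms. On the cone, the two equations on the left of \eqref{eq:null} become
\[\partial_r(r^2\rho)=\dv_a\dot a-r^2w_L,\qquad\partial_r(r^2\varsigma)=\curl_a\dot a.\]
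Since $\omega$ is constant along each generator, Lemma \ref{lem:nullw} gives
\begin{equation}\label{eq:hodge}\dot Z=\mathcal D\dot a-(r^2j,0),\qquad Z=r^2(\rho+g,\varsigma),\quad j=\D_cg^c+w^\sharp-2g/r.\end{equation}
Put
\[f=\nrm{\dot a}_2+r^{-1}\nrm Z_2+\lm^{-1},\qquad f_1=\nrm j_{L^2(S_r)}+\lm^{-1}.\]
By Lemma \ref{lem:flux} and $|g|\lesssim W_\lm/\lm$, we have $\nrm f_{L^2}\lesssim1$.

\step{Step 2. Proof that $\nrm{f_1}_{L^1}\la1$}
By \eqref{eq:p4} and \eqref{eq:trace}, $\nrm g_{L^2(S_r)}\lesssim\min(r\lm,1)$. So $g/r$ contributes $O(\log\lm)$. For the other terms we use \eqref{eq:duh} and \eqref{eq:transl}. The term $\D_cg^c$ contributes at most
\[\lm\int(m\lm)^{-2}\nrm{\sg_{(m\lm)}}_\cC\nrm{F_{(m\lm)}}_{L^2L^\infty}\,d\varpi\la\int m^{b-1}\,d\varpi\lesssim1.\]
The source $|F|W_\kp$ of $w^\sharp$ contributes at most
\[\int(m\lm)^{-2}\nrm{F_{(m\lm)}}_{L^2L^\infty}\nrm{W_\lm}_\cC\,d\varpi\la1.\]
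By Cauchy-Schwarz, the source $\kp|\sg|\sG$ contributes $\la\int m^{b-1}d\varpi$, provided that
\begin{equation}\label{eq:bern}\int_0^{r_z}\sup_{S_r}K^m*|\sg_{(m\lm)}|^2\,dr\la\lm^2m^b.\end{equation}

For $m\le2$, \eqref{eq:bern} follows from \eqref{eq:S}. For $m\ge2$ we have $K^m\lesssim K_{\lm^{-2}}$. Moving a point of $S_r$ by at most $1/\lm$ changes $\omega$ by $O(\langle\lm r\rangle^{-1})$, and so changes $\sg$, at a fixed point of $\R^3$, by $O(\langle\lm r\rangle^{-1}|F|)$. Averaging over such moves when $r\ge1/\lm$ gives
\[\sup_{S_r}K^m*|\sg_{(m\lm)}|^2\lesssim\lm^2\int_{S_r}K_{\lm^{-2}}*|\sg_{(m\lm)}|^2+\langle\lm r\rangle^{-2}\lm^3m^b.\]
For $r\le1/\lm$ the last term alone suffices. Integrating in $r$ proves \eqref{eq:bern}.

\step{Step 3. Inversion of the Hodge system}
By \eqref{eq:p1}, \eqref{eq:p4} and $r\le\lm$, the functions $\dot a$, $Z/r$ and $rj$ are $O(\lm^3)$ pointwise. Choose $p>2$ with $4(1-2/p)=\epsilon$. Interpolation gives
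\[\nrm{\dot a}_p+r^{-1}\nrm Z_p\la f,\qquad\nrm{rj}_p\la f_1.\]
Let $H$ be as in Lemma \ref{lem:ell} for the connection $a(r)$, and define
\[\beta=H^{-1}\mathcal D^*Z,\qquad\gamma=\dot a-\dot\beta.\]
Then $\nrm{D\beta}_2\lesssim rf$ and $\nrm\beta_\infty\la rf$, and $\beta\to0$ as $r\to0$. The Weitzenb\"ock formula on $\bbS^2$ reads $\mathcal D^*\mathcal D=H+O(r^2|\varsigma|)$. Differentiating $H\beta=\mathcal D^*Z$ in $r$ and using \eqref{eq:hodge}, we obtain $H\gamma=u_0+D^*u_1$ with
\[|u_0|\lesssim|\dot a|(|Z|+|D\beta|),\qquad|u_1|\lesssim|\dot a||\beta|+r^2|j|.\]
Lemma \ref{lem:ell}, with $1/p_0=1/p+1/2$, gives $\nrm\gamma_\infty\la r(f^2+f_1)$. Hence
\begin{equation}\label{eq:kick}a=\beta+\Gamma,\qquad\Gamma=\int_0^r\gamma,\qquad\nrm\Gamma_\infty\le\int_0^r\nrm\gamma_\infty\la r.\end{equation}
In particular $\nrm a_\infty\la r(1+f)$.

\step{Step 4. Conclusion}
If $r\le1$, then $\nrm a_2\le\int_0^rf\lesssim1$. If $r>1$, choose $r'\in[r-1,r]$ with $f(r')\lesssim1$. Then $\nrm{a(r')}_\infty\la r$ and $\nrm{a(r)-a(r')}_2\lesssim1$. This proves the first estimate.

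The term $|a|^2$ is handled by
\[|a|^2\le4\sP^2r^2+2\nrm a_\infty(|a|-\sP r)_+.\]
For $\dv a$, let $Z_1$ be the first component of $Z$. Integrating \eqref{eq:hodge} gives
\[\dv a=Z_1+\int_0^rr'^2j\,dr'-\int_0^r[a_c,\dot a_c].\]
By \eqref{eq:kick} and an integration by parts,
\[\int_0^r[a_c,\dot a_c]=\int_0^r[\beta_c,\dot a_c]+[\Gamma_c,a_c]-\int_0^r[\gamma_c,a_c].\]
The term $Z_1$ has $L^2$ norm at most $rf$. The integrals containing $j$ and $\beta$ have $L^2$ norm $\la r$. By \eqref{eq:kick} and the first estimate, each of the last two terms is the sum of a function with $L^\infty$ norm $\la r^2$ and one with $L^2$ norm $\la r$. Enlarging $\sP$ completes the proof.
\end{proof}

\subsection{The Kirchhoff formula}
We keep the gauge on $C_z$. Here $\iint$ means $\int_0^{r_z}\int_{\bbS^2}d\omega\,dr$. In polar coordinates about $x_z$, a $\mathfrak g$-valued function $\phi$ satisfies
\[r\D^\mu\D_\mu\phi=\D_L\D_{\Lb}(r\phi)+r[\rho,\phi]+r^{-1}\Delta_a\phi.\]
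On the cone $\D_L=\partial_r$. Also
\[\int_{\bbS^2}\Delta_a\phi=\int_{\bbS^2}\big([a_c,[a_c,\phi]]-[\dv a,\phi]\big).\]
Integrating over the cone, we obtain the formula of \cite{EM,KR1} in the form
\begin{equation}\label{eq:kirch}
\begin{split}
4\pi\phi(z)={}&\int_{\bbS^2}\D_{\Lb}(r\phi)\big|_{r=r_z}d\omega-\iint r\D^\mu\D_\mu\phi\\
&+O\Big(\iint\big(r|\rho|+r^{-1}(|\dv a|+|a|^2)\big)|\phi|\Big).
\end{split}
\end{equation}

We apply this to the Cartesian components of $F$. By the Bianchi identity,
\[\D^\gamma\D_\gamma F_{\mu\nu}=\D_\nu w_\mu-\D_\mu w_\nu+O\big(|[F_\mu{}^\gamma,F_{\nu\gamma}]|\big).\]
Let $n=dt+\omega\cdot dx$. If $\sg=0$, then $F=n\wedge E_c\,dx^c$ and the commutator vanishes. So the commutator is $O(|\sg||F|)$.

Each $\D_\mu$ equals $n_\mu\D_\omega$ plus a derivative tangent to the cone. In the terms $\D_\mu w_\nu$ we integrate the tangential derivatives by parts. This gives
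\[|F(z)|\lesssim I_1+I_2+I_3,\]
where
\begin{align*}
I_1&=\int_{\bbS^2}\big(|F|+r|\D F|+r|w|\big)\big|_{r=r_z}\,d\omega,\\
I_2&=\iint r\big(|\sg||F|+|n\wedge\D_\omega w|\big),\\
I_3&=\iint\big(r^{-1}(|\dv a|+|a|^2)|F|+(1+|a|)|w|\big).
\end{align*}
We estimate these in $L^2_{t_z}L^\infty_{x_z}$, using two elementary bounds.

The first is the endpoint Strichartz estimate with a logarithmic loss. For $\mathcal T(t)\psi=|\nabla|^{-1}\sin(t|\nabla|)K_{\lm^{-2}}*\psi$,
\begin{equation}\label{eq:free}\nrm{\mathcal T\psi}_{L^2L^\infty([0,\lm])}\lesssim(\log\lm)^{1/2}\nrm\psi_{L^2}.\end{equation}
Indeed, the kernel of $\mathcal T(t)\mathcal T(t')^*$ is $(8\pi|x|)^{-1}1_{|t-t'|\le|x|\le t+t'}$ convolved with a Gaussian of width $1/\lm$. It is $O(\min(\lm,|t-t'|^{-1}))$, and Schur's test applies. Recall that $\mathcal T(r)\psi$ is $r$ times the mean of $K_{\lm^{-2}}*\psi$ over a sphere of radius $r$.

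The second bound is as follows. Suppose that for each $z$ we are given $f\ge0$ with $\nrm f_{L^2(0,r_z)}\lesssim1$. Then
\begin{equation}\label{eq:nf}\Big\Vert\int_0^{r_z}(1+f)\,\nrm{(K^m*\sF_{(m\lm)}^2)^{1/2}}_2\,dr\Big\Vert_{L^2_{t_z}L^\infty_{x_z}}\la m^{(1+b)/2}\lm^{1-\delta/4}.\end{equation}
To prove it, split the integral at $r_0=\lm^{-\delta/2}/m$. The part $r\le r_0$ is at most a constant times
\[\Big(\int_0^{\min(r_0,r_z)}\nrm{\sF_{(m\lm)}(t_z-r)}_{L^\infty}^2dr\Big)^{1/2},\]
whose $L^2_{t_z}$ norm is $\la r_0^{1/2}m^{1+b/2}\lm$. For $r\ge r_0$, the inner norm is $O(r^{-1}\lm^{1/2}m^{b/2})$ by \eqref{eq:p3} and \eqref{eq:trace}. So this part is $\la r_0^{-1/2}\lm^{1/2}m^{b/2}$ for every $z$, and taking the $L^2_{t_z}$ norm costs $\lm^{1/2-\delta/2}$. Both contributions are as claimed.

\step{The term $I_1$} By \eqref{eq:p3} and \eqref{eq:p4}, $|\D F|+|w|\lesssim K_{\lm^{-2}}*\psi$ at time $t_0$, with $\nrm\psi_{L^2}\lesssim\lm$. Also $\nrm F_2\lesssim\min(\lm^{3/2},\lm^{1/2}/r)$. So by \eqref{eq:free}, $I_1$ has norm $O(\lm(\log\lm)^{1/2})$.

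\step{The term $I_2$} The form $n\wedge w$ involves only $w_L$ and $w_c$. By \eqref{eq:onegood} and \eqref{eq:duh},
\[|n\wedge\D_\omega w|\lesssim\int m^{-1}K^m*(\sG\sF)_{(m\lm)}\,d\varpi.\]
Apply Cauchy-Schwarz and then \eqref{eq:nf} with $f=m^{-b/2}\nrm{(K^m*\sG_{(m\lm)}^2)^{1/2}}_{L^2(S_r)}$. This $f$ is admissible by \eqref{eq:transl} and Lemma \ref{lem:flux}. The term $|\sg||F|$ is the case $m=1$. So $I_2$ has norm $\la\lm^{1-\delta/4}(1+\int m^{b-1/2}d\varpi)\lesssim\lm^{1-\delta/4}$.

\step{The term $I_3$} By Lemma \ref{lem:cone},
\[I_3\la\iint r(|F|+W_\lm)+\int_0^{r_z}(1+f)\nrm F_2\,dr+\int_0^{r_z}\nrm{W_\lm}_2\,dr.\]
By \eqref{eq:free} and Minkowski's inequality, the first term has norm
\[\la\nrm{F_{(2\lm)}}_{L^1L^2}+\nrm{W_\lm}_{L^1L^2}\la\lm^{1-\delta}.\]
The second is covered by \eqref{eq:nf}. By \eqref{eq:trace} and Young's inequality in time, the third has norm $\la\lm^{1/2}\nrm{W_\lm}_{L^2L^2}\la\lm^{1-\delta/2}$.

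\medskip
Altogether $\nrm F_{L^2L^\infty}\lesssim\lm(\log\lm)^{1/2}+\lm^{1-\delta/4+C\epsilon}$. Hence $\nrm F_{L^2L^\infty}\le\lm^{1+\epsilon}$ if $\Lambda_1$ is large. Together with Lemma \ref{lem:flux}, this proves Proposition \ref{prop:str}.\qed

\section{Increments of energy and flux: Proof of Proposition \ref{prop:inc}}\label{sec:inc}
\subsection{A trilinear estimate}
For $\mathfrak g$-valued fields $X=(E,B)$, define
\begin{gather*}
J[X]=(\partial_tE+\curl B,\ \partial_tB-\curl E,\ \dv E),\\
\cQ(X^1,X^2,X^3)=\int_{\R^3}\langle[E^1_k,\partial_iE^2_k-2\partial_kE^2_i],E^3_i\rangle\,dx.
\end{gather*}
Let $\{\psi_1,\psi_2,\psi_3\}$ denote the product of the $L^\infty_x$ norm of one entry and the $L^2_x$ norms of the other two.

\begin{lemma}\label{lem:tri}
Let $X^j$ have spatial frequency $|\xi|\sim\kp_j$, and let $X^3$ vanish near the endpoints of $I$. Put $J^j=J[X^j]$, $\kp=\min\kp_j$ and $\bar\kp=\max\kp_j$. For $0<\ell\le\kp$,
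\begin{align*}
\Big|\int_I\cQ\,dt\Big|\lesssim{}&\frac{\bar\kp\ell}\kp\int_I\{X^1,X^2,X^3\}\,dt\\
&+\frac{\bar\kp}\ell\int_I\big(\{J^1,X^2,X^3\}+\{X^1,J^2,X^3\}+\{X^1,X^2,J^3\}\big)\,dt.
\end{align*}
The entry placed in $L^\infty$ may be chosen freely in each term. One may also first split $J^j$ into summands, and choose separately for each.
\end{lemma}

\begin{proof}
Let $\mathbf P$ be the Leray projection, and write
\[E=E_++E_-+\nabla\Delta^{-1}\dv E,\qquad E_\pm=\tfrac12(\mathbf PE\pm i|\nabla|^{-1}\curl B).\]
The fields $E_\pm$ are divergence-free, and $(\partial_t\mp i|\nabla|)E_\pm$ is a multiplier of order zero applied to $J$. Terms containing a gradient part are acceptable by H\"older's inequality, since $\ell\le\kp$.

For the other terms, let $\xi_1+\xi_2+\xi_3=0$ be the frequencies, and put $\Xi=\xi_1\times\xi_2$. Decompose smoothly into the regions $|\Xi|\sim\phi\kp\bar\kp$, for dyadic $\ell/\kp<\phi\lesssim1$, and the region $|\Xi|\lesssim\phi\kp\bar\kp$ with $\phi=\ell/\kp$. Take as independent variables a lowest frequency $\xi$ and a highest frequency $\xi'$. Localize the direction of $\xi'$ to a cap of radius $\phi$. All three frequencies then make an angle $O(\phi)$ with the axis of the cap. Moreover $\xi$ and $\xi'$ lie in boxes of dimensions $\kp\times\phi\kp\times\phi\kp$ and $\bar\kp\times\phi\bar\kp\times\phi\bar\kp$.

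Say that a symbol has \emph{size $S$} if all its derivatives are $O(S)$ once these boxes are rescaled to unit cubes. Its kernel then has $L^1$ norm $O(S)$. The two factors placed in $L^2$ may be restricted in frequency to the $O(\phi)$ double cone about the axis, and these cones have bounded overlap. So after summing over the caps, the trilinear form is $O(S\{\cdot,\cdot,\cdot\})$.

The symbol of $\cQ$ contains $\xi_2\cdot\widehat E^j_\pm$ with $j=1$ or $3$. This equals
\[|\xi_j|^{-2}(\xi_j\times\xi_2)\cdot(\xi_j\times\widehat E^j_\pm),\]
and $\xi_j\times\xi_2=\pm\Xi$ has size $\phi\kp\bar\kp$. So the symbol has size $\phi\bar\kp$. The region $\phi=\ell/\kp$ thus gives the first term of the estimate.

In the remaining regions we divide by $\Phi=\pm|\xi_1|\pm|\xi_2|\pm|\xi_3|$ and integrate by parts in $t$. Up to sign, $\Phi$ is one of the four functions
\[|\xi|\pm(|\xi'|-|\xi+\xi'|),\qquad|\xi'|+|\xi+\xi'|\pm|\xi|.\]
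The first two have size $\kp$, and the last two have size $\bar\kp$. By Heron's formula, their product is $4|\Xi|^2$. Hence $1/\Phi$ has size $\kp\bar\kp^2/(\phi\kp\bar\kp)^2=1/(\kp\phi^2)$. The resulting terms contain one $J^j$ and a symbol of size $\bar\kp/(\kp\phi)$. Summing over $\phi>\ell/\kp$ gives $\bar\kp/\ell$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:inc}}
All norms are now over $I$, and $|I|\le\lm^{1-\delta}$. By Proposition \ref{prop:str}, both \eqref{eq:S} and Lemma \ref{lem:flux} hold on $I$. For $\lm^{\delta/4}\le\kp\le\lm$ we have $M(\kp)\le1$, so $\Lambda_1\le\Lambda(\kp)\le\lm$ and $\tau(\kp)\ge\kp^{1-\delta}$. Covering $I$ by $O(\lm/\kp)$ intervals of length $\tau(\kp)$ gives
\begin{equation}\label{eq:low}\nrm{\sF_{(\kp)}}_{L^2L^\infty}\la(\kp\lm)^{1/2}\qquad(\lm^{\delta/4}\le\kp\le\lm).\end{equation}

By \eqref{eq:heat}, the spatial components of $w$ can be written as
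\[w=\int_1^\infty w^m\frac{dm}m+\tilde w,\qquad w^m=2\lm'^{-2}\cP(\lm^{-2},\lm'^{-2})Q_{(\lm')},\qquad\lm'=m\lm.\]
Here $\tilde w$ is generated by the source $O(|F||w|)$. By \eqref{eq:p4} and \eqref{eq:S}, $\nrm{\tilde w}_{L^2L^1}\la\lm^{-2}$, so $\tilde w$ contributes $\la\lm^{-1}$. Since $b<1/2$ and $\epsilon$ is small, it suffices to prove
\begin{equation}\label{eq:goal}\Big|\iint_\Omega\langle w^m_k,E_k\rangle\Big|\la m^{b-1/2}\lm^{-\delta/8}.\end{equation}
From \eqref{eq:S} we have
\begin{equation}\label{eq:wm}\nrm{w^m}_{L^\infty L^1}\lesssim m^{b-1}\lm^{-1},\qquad\nrm{w^m}_{L^2L^2}\la m^b.\end{equation}
Put
\[h=\lm^{-\delta/4}/m.\]
If $h\le1/\lm$, then \eqref{eq:wm} and $\nrm F_{L^1L^\infty}\la\lm^{3/2-\delta/2}$ give the bound $m^{b-1}\lm^{1/2-\delta/2}\le m^{b-1/2}\lm^{-3\delta/8}$. So we assume $h>1/\lm$. In particular $m\le\lm$.

\step{Step 1. Smoothing the boundary of $\Omega$}
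Let $0\le\chi\le1$ be supported in the interior of $\Omega$, with $|\partial^k\chi|\lesssim h^{-k}$ and $\chi=1$ at distance at least $h$ from $\partial\Omega$. The set where $\chi\ne1_\Omega$ lies in two time slabs of thickness $h$ and, if $\Omega$ is a cone with vertex $z$, in the shell $\Sigma$ swept out by the cones with vertices $(t',x_z)$, $t_z-2h\le t'\le t_z$.

The slabs contribute $\la m^{b-1}h^{1/2}$, by \eqref{eq:wm} and \eqref{eq:S}. On $\Sigma$ we use \eqref{eq:onegood}:
\[|\langle w^m_k,E_k\rangle|\lesssim\lm'^{-1}|F|\,K^m*(\sG\sF)_{(\lm')}+|w^m||\rho|.\]
Since $\nrm\psi_{L^2(\Sigma)}\lesssim h^{1/2}\nrm\psi_\cC$, the two terms contribute $\la m^{b-1}h^{1/2}$ and $\la m^bh^{1/2}$. As $m^bh^{1/2}=m^{b-1/2}\lm^{-\delta/8}$, we may replace $1_\Omega$ by $\chi$ in \eqref{eq:goal}.

\step{Step 2. Local gauges}
Take cutoffs $\eta_q$ adapted to a grid of space-time cubes $q$ of side $h$, with $\sum\eta_q^3=1$. Let $q^*$ be the intersection with $I\times\R^3$ of a slightly larger cube containing $\operatorname{supp}\eta_q$. On $q^*$, choose the caloric gauge in which $A_{(1/h)}$ is radial about a point of $q^*$. Define
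\[\sa(t)=h^{-1}+\int_{1/h}^{2\lm'}\kp^{-1}\nrm{F_{(\kp)}(t)}_{L^\infty}\frac{d\kp}\kp.\]
By \eqref{eq:low} and \eqref{eq:S},
\[\nrm\sa_{L^2}\la\lm^{1/2-\delta/2}h^{-1}+(\lm h)^{1/2}+m^{b/2}\lesssim\sA:=m\lm^{1/2-\delta/8}.\]
By \eqref{eq:p1}, $|\partial_x^kA_{(1/h)}|\lesssim h^{-1-k}$ for $k=0,1$. Integrating $\partial_sA_\mu=\D_kF_{k\mu}$, and using \eqref{eq:p3} and \eqref{eq:mp}, we obtain on $q^*$
\[|A_{(\kp)}|+\kp^{-1}|\partial_xA_{(\kp)}|+\kp^{-1}|F_{(\kp)}|\lesssim\min(\kp,\sa)\qquad(1/h\le\kp\le\lm').\]
Let $\zeta$ be $\eta_q$, $\eta_q^2$ or $\eta_q\chi$. At these levels, every $\mathfrak g$-valued function $Y$ satisfies
\begin{equation}\label{eq:flat}|(\partial_s-\Delta)(\zeta Y)-\zeta\cL Y|\lesssim\sa(|\D Y|+\kp|Y|)1_{q^*}.\end{equation}
By \eqref{eq:max} and \eqref{eq:p4}, we also have
\begin{equation}\label{eq:src}|J[\zeta F_{(\kp)}]|+\kp^{-1}|\partial_xJ[\zeta F_{(\kp)}]|\lesssim(\sa\sF_{(\kp)}+W_\kp)1_{q^*}.\end{equation}
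From now on, $L^2_x$ norms include an $\ell^2$ sum over $q$, and $L^\infty_x$ norms include a supremum over $q$.

\step{Step 3. Reduction to the form $\cQ$}
Let $s=\lm^{-2}$ and $s'=\lm'^{-2}$, and put
\[X^1=X^2=\eta_qF_{(\lm')},\qquad X^3=e^{(s-s')\Delta}(\eta_q\chi F_{(\lm)}).\]
Apply \eqref{eq:flat} with $\zeta=\eta_q^2$ to $Y(s'')=2\lm'^{-2}\cP(s'',s')Q_{(\lm')}$, for $s'<s''\le s$. By \eqref{eq:p2},
\[\nrm{\D Y}_{L^1}+(s'')^{-1/2}\nrm Y_{L^1}\lesssim(s''-s')^{-1/2}m^{b-1}\lm^{-1}.\]
So $\eta_q^2w^m$ differs from $2\lm'^{-2}e^{(s-s')\Delta}(\eta_q^2Q_{(\lm')})$ by errors whose $L^1_x$ norms have sum $O(\sa\,m^{b-1}\lm^{-2})$. Replacing $\D$ by $\partial$ in \eqref{eq:Qi} and moving $\eta_q$ inside the derivatives gives an error of no larger size. Paired with $F$, these errors contribute
\[\la\sA m^{b-1}\lm^{-1}\le m^{b-1/2}\lm^{-\delta/8},\]
since $m\le\lm$. It therefore remains to prove
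\begin{equation}\label{eq:goal2}\sum_q\Big|\int_I\cQ(X^1,X^2,X^3)\,dt\Big|\la\lm'\,m^b\cdot m^{1/2}\lm^{1-\delta/8}.\end{equation}

\step{Step 4. Bounds for the factors}
By \eqref{eq:S}, \eqref{eq:src} and \eqref{eq:W} with $\kp=\lm'$,
\begin{equation}\label{eq:high}\nrm{X^j}_{L^\infty L^2}\lesssim m^{b/2},\quad\nrm{X^j}_{L^2L^\infty}\la m^{b/2}\lm',\quad\nrm{J^j}_{L^2L^2}\la m^{b/2}\sA.\end{equation}
For $j=3$ the factors $m^{b/2}$ can be omitted.

Decompose each $X^j$ into dyadic pieces $P_{\kp_j}X^j$ with $\kp_j\in2^{\mathbb N_0}/h$. The lowest piece contains all frequencies $\lesssim1/h$. We have the same bounds for one derivative, at the cost of a factor $\lm'$. So the bounds \eqref{eq:high} for $P_{\kp_j}X^j$ gain a factor $\min(1,\lm'/\kp_j)$. Fix a triple of frequencies, with minimum $\kp$ and maximum $\bar\kp$. We may assume that the two largest are comparable. Put $\nu=\min(\kp,\lm)$.

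We single out one factor $u$, for which we will arrange that
\begin{equation}\label{eq:u}
\begin{gathered}
\nrm u_{L^2L^\infty}\la(\nu\lm)^{1/2},\qquad J[u]=J'+J'',\\
\nrm{J'}_{L^1L^\infty}\la(\nu\lm)^{1/2}\sA,\qquad\nrm{J''}_{L^2L^2}\la\nu^{1/2}.
\end{gathered}
\end{equation}
If $\kp\ge\lm$, take $u=P_{\kp_3}X^3$. Then \eqref{eq:u} follows from \eqref{eq:src} and Lemma \ref{lem:flux}, with the same gain $\min(1,\lm'/\kp_3)$.

If $\kp<\lm$, consider a factor of lowest frequency. It is built from $\zeta F_{(\lm_*)}$, where $\lm_*$ is $\lm$ or $\lm'$. By \eqref{eq:flat} and \eqref{eq:heat},
\[e^{(\kp^{-2}-\lm_*^{-2})\Delta}(\zeta F_{(\lm_*)})=\zeta F_{(\kp)}+\mathcal R,\]
where
\[\nrm{\mathcal R}_{L^1L^\infty}\lesssim\nrm\sa_{L^2}\int_\kp^{\lm_*}\nrm{\sF_{(\kp')}}_{L^2L^\infty}\frac{d\kp'}{\kp'^2}\la\sA(\lm h)^{1/2}(\lm_*/\lm)^{b/2}.\]
The operators $P_\kp e^{y\Delta}$ with $|y|\le\kp^{-2}$ have uniformly integrable kernels. So the factor equals $u+\mathcal R'$, where $u$ and $\mathcal R'$ are obtained by applying one of these operators to $\zeta F_{(\kp)}$ and to $\mathcal R$.

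The first bound in \eqref{eq:u} is then \eqref{eq:low}. To split $J[u]$, use \eqref{eq:src} and divide the integral defining $W_\kp$ at $\lm$. By \eqref{eq:low}, the lower part has $L^1L^\infty$ norm $\la\lm\le(\kp\lm)^{1/2}\sA$. It goes into $J'$, together with $\sa\sF_{(\kp)}$. By \eqref{eq:W}, the upper part has $L^2L^2$ norm $\la\kp^b$, and it gives $J''$. This proves \eqref{eq:u}.

\step{Step 5. Summation}
Put $\Theta=\bar\kp\min(1,\lm'/\bar\kp)^2$. We estimate the contribution of $\mathcal R'$ by H\"older's inequality. If $\lm_*=\lm'$, then $X^3$ is one of the other two factors, and its better bound cancels $(\lm_*/\lm)^{b/2}$. In either case the contribution is
\[\la\Theta m^b\sA(\lm h)^{1/2}=\Theta m^b\cdot m^{1/2}\lm^{1-\delta/4}.\]

To the main term we apply Lemma \ref{lem:tri} with $\ell=(\nu/h)^{1/2}\le\kp$. If $\kp=1/h$, then $\ell=\kp$, and we use instead H\"older's inequality, which gives the first term in that lemma. We place $u$ or $J'$ in $L^\infty_x$. In the term containing $J''$, we place one of the other two factors in $L^\infty_x$. The sum over $q$ is handled by Cauchy-Schwarz at each time. By \eqref{eq:high} and \eqref{eq:u}, the result is
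\begin{align*}
&\la\Theta m^b\Big(\frac\ell\nu|I|^{1/2}(\nu\lm)^{1/2}+\frac1\ell\big((\nu\lm)^{1/2}\sA+\nu^{1/2}\lm'\big)\Big)\\
&\lesssim\Theta m^b\big(h^{-1/2}\lm^{1-\delta/2}+h^{1/2}m\lm\big)\\
&\lesssim\Theta m^b\cdot m^{1/2}\lm^{1-\delta/8}.
\end{align*}
There are $O(\log(2+\bar\kp h))$ triples with a given $\bar\kp$, and
\[\sum_{\bar\kp}\Theta\log(2+\bar\kp h)\lesssim\lm'\log\lm.\]
This proves \eqref{eq:goal2}. Proposition \ref{prop:inc} follows, and with it Theorem \ref{thm:C} and the Main Theorem.\qed

\end{document}
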